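\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On quasimorphisms of elementary groups over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The universal lattices are the groups $SL_n(\Z[x_1,\dots,x_k])$, $n\geq 3$. We show that they have no unbounded quasimorphisms, and that the same holds for the elementary group $E_n(R)$ of any commutative ring. This settles a problem left open by M.~Mimura and completes the answer to a question of M.~Ab\'ert and N.~Monod.

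The proof compares the powers of a matrix with the powers of its companion matrix. The main tool is a version of Suslin's monic inversion theorem which controls word length.

As applications we obtain Monod's property (TT) for universal lattices with $n\geq 4$, and the vanishing of the second real bounded cohomology of $GL_n(R)$ for $n\geq 5$.
\end{abstract}

\section{Introduction}

Let $R$ be a commutative ring with unit and let $n\geq 3$. We write $t_{ij}(a)$ for the elementary matrix with entry $a$ in position $(i,j)$, and $E_n(R)$ for the group generated by these matrices. \emph{The length} $\ell(g)$ of $g\in E_n(R)$ is the least number of elementary matrices with product $g$. A.~Suslin \cite{Sus77} proved that $E_n(R)=SL_n(R)$ for $R=\Z[x_1,\dots,x_k]$. This group is called \emph{a universal lattice}. It has Kazhdan's property (T), by a theorem of Y.~Shalom and L.~Vaserstein (see \cite{Sha06,EJ10}).

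\emph{A quasimorphism} on a group $G$ is a function $\ph\colon G\to\R$ whose \emph{defect}
$$D=\sup_{g,h\in G}|\ph(gh)-\ph(g)-\ph(h)|$$
is finite. It is \emph{homogeneous} if $\ph(g^N)=N\ph(g)$ for all $N\in\Z$. Every quasimorphism is at distance at most $D$ from a homogeneous one, and homogeneous quasimorphisms are invariant under conjugation \cite{Cal09}.

If the function $\ell$ is bounded, then all quasimorphisms on $E_n(R)$ are bounded. This applies to rings of integers \cite{CK83} and to $\mathbb F_q[x]$ \cite{Nic18}. However, W.~van der Kallen \cite{vdK82} showed that $\ell$ is unbounded for $R=\C[x]$, and for $R=\Z[x]$ it is not known whether $\ell$ is bounded. Ab\'ert and Monod \cite{Mon06} asked whether $SL_n(F[x])$, where $F$ is a field, can have an unbounded quasimorphism. Mimura \cite{Mim10} proved that there are none when $R$ is Euclidean and $n\geq 6$. For universal lattices with $n\geq 4$ he proved that quasi-cocycles in $L^p$-spaces are bounded modulo invariant vectors \cite{Mim11}. This leaves exactly the case of quasimorphisms, which to our knowledge has remained open. Our main result is the following.

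\begin{theorem}
\label{th:main}
Let $R$ be a commutative ring and $n\geq 3$. Then every quasimorphism on $E_n(R)$ is bounded.
\end{theorem}

In particular, this holds for all universal lattices and for $SL_n(F[x_1,\dots,x_k])$. No relation between $n$ and $k$ is needed. By Bavard duality \cite{Bav91}, the theorem says that the stable commutator length vanishes on $E_n(R)$. It does not decide whether $\ell$ is bounded on a universal lattice.

\subsection{Powers of a matrix}

We write $e_1,\dots,e_n$ for the standard basis. For a unit $u$ we set $\delta(u)=\diag(u,1,\dots,1)$, and we set $J=\delta(-1)$. Let $g\in SL_n(R)$ have characteristic polynomial $t^n-c_nt^{n-1}-\dots-c_1$, so that $c_1=(-1)^{n-1}$. \emph{The companion matrix} $T$ of $g$ is defined by
$$Te_i=e_{i+1}\quad(i<n),\qquad Te_n=c_1e_1+\dots+c_ne_n.$$
We have $T=P\,t_{1n}(c_2)\cdots t_{n-1,n}(c_n)$ with a fixed matrix $P\in SL_n(\Z)$. So $T\in E_n(R)$, and $\ell(T)$ is bounded in terms of $n$. The matrices $g$ and $T$ need not be conjugate. Nevertheless, their powers stay close to each other in the following sense.

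\begin{theorem}
\label{th:powers}
Let $n\geq 3$, let $g\in E_n(R)$, and let $T$ be the companion matrix of $g$.
\begin{enumerate}
\item The matrices $(T^Ng^{-N}J)^{4n}$, $N\geq 1$, have bounded length in $E_n(R)$.
\item Set $k=gJg^{-1}J$. There is $k_0\in E_n(R)$ with $\ell(k_0)\leq 8$ such that the matrices $k^Nk_0^{-N}$, $N\geq 1$, have bounded length in $E_n(R)$.
\item In $E_{n+1}(R)$ the matrices $T^Ng^{-N}\oplus 1$ have bounded length, and $\ell(g^N\oplus 1)=O(\log N)$.
\end{enumerate}
\end{theorem}

The bounds depend on $g$. Theorem \ref{th:main} will follow from the first two items.

Let us describe the idea of the proof. We include $g$ in a family $h(X)$ which becomes conjugate to its companion matrix after inverting one monic polynomial. The same conjugation works for all powers of $h(X)$. We then show that a fixed monic denominator can be removed without losing the bound on the length. To do this we regard a sequence of matrices as one matrix over a product of rings, as in \cite{vdK82}. For $2\times 2$ matrices, control of powers through the characteristic polynomial goes back to D.~Carter and G.~Keller \cite{CK83}.

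\subsection{Application to bounded cohomology and group actions}

We write $H^2_b$ for the second bounded cohomology of a discrete group.

\begin{corollary}
\label{cor:cohomology}
Let $E_n(R)\subset G\subset GL_n(R)$ be a subgroup. If $n\geq 3$, then every homogeneous quasimorphism on $G$ is a homomorphism. If $n\geq 5$, then $H^2_b(G,\R)=0$.
\end{corollary}

Let $\pi$ be an isometric linear representation of $G$ on a Banach space $V$. \emph{A quasi-cocycle} is a map $b\colon G\to V$ such that $b(gh)-b(g)-\pi(g)b(h)$ is bounded. A group has \emph{property (TT)} if all quasi-cocycles of its unitary representations are bounded \cite{Mon01}.

\begin{corollary}
\label{cor:TT}
Let $n\geq 4$ and $1<p<\infty$. Every quasi-cocycle of an isometric representation of $SL_n(\Z[x_1,\dots,x_k])$ on an $L^p$-space is bounded. In particular, this group has property (TT).
\end{corollary}

\begin{corollary}
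\label{cor:hyperbolic}
Let $n\geq 3$. In an isometric action of $E_n(R)$ on a geodesic Gromov hyperbolic space, no element is loxodromic.
\end{corollary}

\section{Sequences of bounded length}

\subsection{Preliminary lemmas}

All rings are commutative and $n\geq 3$. We set $[x,y]=xyx^{-1}y^{-1}$. The following lemma is due to Suslin \cite{Sus77}. We recall the proof, since we need the bound on the length.

\begin{lemma}
\label{lemma:conjugation}
Let $s$ be a non-zero-divisor in a ring $A$, let $\gamma\in GL_n(A_s)$ and let $i\ne j$. There is $m\geq 0$ such that for every $p\in A$ the matrix $\gamma\, t_{ij}(s^mp)\gamma^{-1}$ lies in $E_n(A)$. Its length is bounded in terms of $n$.
\end{lemma}

\begin{proof}
Let $v$ be the $i$-th column of $\gamma$. Let $z$ and $w$ be the $i$-th and the $j$-th rows of $\gamma^{-1}$. Then $\gamma t_{ij}(a)\gamma^{-1}=1+avw$. Since $zv=1$ and $wv=0$, we have
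$$w=\sum_{k<l}w^{kl},\qquad w^{kl}=(w_kz_l-w_lz_k)(v_le_k^{\top}-v_ke_l^{\top}).$$
Each row $w^{kl}$ has a zero entry and satisfies $w^{kl}v=0$. So $1+avw=\prod_{k<l}(1+avw^{kl})$. Choose $r$ such that $s^rv$ and all $s^rw^{kl}$ have entries in $A$, and set $m=2r$. For $a=s^mp$ each factor has the form $1+v'w'$, where $v',w'$ have entries in $A$, $w'v'=0$, and $w'_q=0$ for some $q$. Setting $v''=v'-v'_qe_q$, we get
$$1+v'w'=[\,1+v''e_q^{\top},\ 1+e_qw'\,]\cdot(1+v'_qe_qw').$$
Each of the three matrices on the right is a product of $n-1$ elementary matrices.
\end{proof}

Taking $s=1$, we see that $E_n(A)$ is normal in $GL_n(A)$. We write $g\equiv g'$ if $g$ and $g'$ have the same image in $GL_n(A)/E_n(A)$. Diagonal matrices of determinant $1$ lie in $E_n(A)$. So Gaussian elimination gives the following statement.

\begin{lemma}
\label{lemma:Gauss}
If all leading principal minors of $M\in GL_n(A)$ are units, then $M\equiv\delta(\det M)$.
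\end{lemma}

For columns $r,r'\in A^n$ we write $r\sim r'$ if they lie in one orbit of $E_n(A)$. We will use two known theorems. The first is Suslin's monic inversion theorem \cite[\S5]{Sus77}. The second is the local-global principle for unimodular columns, see \cite{Rao85}.

\begin{theorem}
\label{th:Suslin}
Let $B$ be a ring and let $s\in B[X]$ be monic. If a matrix from $SL_n(B[X])$ lies in $E_n(B[X]_s)$, then it lies in $E_n(B[X])$.
\end{theorem}

\begin{theorem}
\label{th:local_global}
Let $r(X)\in A[X]^n$ be unimodular. Assume that $r(X)\sim r(0)$ over $A_\m[X]$ for every maximal ideal $\m$ of $A$. Then $r(X)\sim r(0)$ over $A[X]$. In particular, $r(1)\sim r(0)$ over $A$.
\end{theorem}

\subsection{Monic inversion for sequences}

Set $\Pi=\prod_{N\geq 1}R[X]$. A sequence $(g_N)$ in $GL_n(R[X])$ is an element of $GL_n(\Pi)$. If this element lies in $E_n(\Pi)$, then the matrices $g_N$ lie in $E_n(R[X])$ and have bounded length.

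We identify $R[X]$ with the ring of constant sequences. A monic polynomial $s\in R[X]$ is a non-zero-divisor in $\Pi$. The localization $\Pi_s$ consists of the sequences in $R[X]_s$ having a common denominator $s^r$.

\begin{proposition}
\label{prop:monic}
Let $s\in R[X]$ be monic. If a matrix from $GL_n(\Pi)$ lies in $E_n(\Pi_s)$, then it lies in $E_n(\Pi)$.
\end{proposition}

\begin{proof}
Set $B=\prod_{N\geq 1}R$. Then $B[X]\subset\Pi$ is the ring of sequences of bounded degree. Inside $\Pi_s$ we have
$$\Pi\cap B[X]_s=B[X],\qquad \Pi_s=s^m\Pi+B[X]_s\quad(m\geq 0).$$
The first equality holds because a sequence $p$ has bounded degree whenever $s^rp$ does. To get the second, write an element of $\Pi_s$ as $p/s^r$ and divide each term of $p$ by $s^{m+r}$ with remainder.

We claim that
$$E_n(\Pi_s)=E_n(\Pi)\cdot E_n(B[X]_s).$$
The argument is the usual one for patching, see \cite{Vor81}. It is enough to check that the right-hand side is stable under right multiplication by $t_{ij}(p)$, $p\in\Pi_s$. Let $\eps_1\in E_n(\Pi)$ and $\eps_2\in E_n(B[X]_s)$. Choose $m$ as in Lemma \ref{lemma:conjugation} for $\gamma=\eps_2$. Write $p=s^mp'+q$ with $p'\in\Pi$ and $q\in B[X]_s$. Then
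$$\eps_1\eps_2t_{ij}(p)=\bigl(\eps_1\cdot\eps_2t_{ij}(s^mp')\eps_2^{-1}\bigr)\cdot\bigl(\eps_2t_{ij}(q)\bigr),$$
and the claim follows.

Now let $\mathbf g\in GL_n(\Pi)$ lie in $E_n(\Pi_s)$. Write $\mathbf g=\eps_1\eps_2$ as above. The entries of $\eps_2=\eps_1^{-1}\mathbf g$ lie in $\Pi\cap B[X]_s=B[X]$, and $\det\eps_2=1$. By Theorem \ref{th:Suslin} we get $\eps_2\in E_n(B[X])\subset E_n(\Pi)$.
\end{proof}

\subsection{A family with a cyclic vector}

For an $n\times n$ matrix $h$ denote by $C(h)$ the matrix with columns $e_1,he_1,\dots,h^{n-1}e_1$. Denote its leading principal minors by $\Delta_1,\dots,\Delta_n$. We have $\Delta_1=1$ and $\Delta_2=h_{21}$.

\begin{lemma}
\label{lemma:family}
Let $g\in E_n(R)$. There is $h\in E_n(R[X])$ with $h(0)=g$ such that each of $\Delta_2,\dots,\Delta_n$ is, up to sign, a monic polynomial of positive degree.
\end{lemma}

\begin{proof}
Define $U(Y)\in E_n(\Z[Y])$ as follows. For $1\leq i\leq n/2$ it acts on the plane spanned by $e_i,e_{n+1-i}$ by the matrix
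$$\begin{pmatrix}y&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\y^{-1}&1\end{pmatrix}\begin{pmatrix}y&0\\0&y^{-1}\end{pmatrix}\begin{pmatrix}1&-y^{-1}\\0&1\end{pmatrix},\qquad y=Y^{n+1-2i}.$$
If $n$ is odd, it fixes the remaining basis vector. Thus
$$U=U_-\diag(Y^{n-1},Y^{n-3},\dots,Y^{1-n})\,U_+,$$
where $U_\pm$ have entries in $\Z[Y^{-1}]$ and are equal to $1$ modulo $Y^{-1}$. Set $f_j=e_1\wedge\dots\wedge e_j$, and let $\pi_j$ be the coordinate projection of the $j$-th exterior power onto the span of $f_j$. We get
\begin{equation}
\tag{*}
\Lambda^jU=Y^{j(n-j)}\pi_j+\text{terms of lower degree in }Y.
\end{equation}

Write $gU(0)^{-1}=\prod_{k=1}^Lt_{i_kj_k}(a_k)$. We can assume that this word ends with the factors $t_{21}(0)t_{32}(0)\cdots t_{n,n-1}(0)$. Set
$$p(X)=\prod_{k=1}^Lt_{i_kj_k}\bigl(a_k+X^{2^k}\bigr).$$
For $1\leq j<n$ let $\mu_j\in R[X]$ be the minor of $p(X)$ with rows $2,\dots,j+1$ and columns $1,\dots,j$.

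Let us show that $\mu_j$ is monic up to sign. Consider the same minor of $\prod_kt_{i_kj_k}(x_k)$, where the $x_k$ are independent variables. We have $\Lambda^jt_{i_kj_k}(x_k)=1+x_k\partial_k$, where $\partial_k$ sends each basis polyvector to zero or to a basis polyvector with a sign. So this minor is a sum of distinct square-free monomials with coefficients $\pm1$. It is not zero. Indeed, denote the last $n-1$ variables by $y_1,\dots,y_{n-1}$ and set the others to zero. The matrix becomes lower bidiagonal with subdiagonal $y_1,\dots,y_{n-1}$, and the minor becomes $y_1\cdots y_j$. Finally, the substitution $x_k=a_k+X^{2^k}$ turns distinct square-free monomials into monic polynomials of distinct degrees. So $\mu_j$ is monic up to sign.

Set $h=p(X)U(Y)$ and $\omega_j=e_1\wedge he_1\wedge\dots\wedge h^{j-1}e_1$. Then $\Delta_j$ is the coefficient of $f_j$ in $\omega_j$, and
$$\omega_{j+1}=e_1\wedge(\Lambda^jp)(\Lambda^jU)\omega_j.$$
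Let $d_j=\sum_{i<j}i(n-i)$. The coefficient of $f_{j+1}$ in $e_1\wedge(\Lambda^jp)f_j$ is $\mu_j$. Using $(*)$ we see by induction that $\omega_j$ has degree at most $d_j$ in $Y$, and that the coefficient of $Y^{d_j}$ in $\Delta_j$ is $\mu_1\cdots\mu_{j-1}$. It remains to substitute $Y=X^M$, where $M$ exceeds the degrees in $X$ of all $\Delta_j$. We have $h(0)=p(0)U(0)=g$.
\end{proof}

\section{Vanishing of quasimorphisms}

\subsection{The proof of Theorem \ref{th:powers}}

The matrix $C(h)$ need not have determinant $1$, and the matrices $\delta(u)$ need not be central in $GL_n(A)/E_n(A)$. To deal with this we need one more lemma.

\begin{lemma}
\label{lemma:commutator}
Let $u$ and $1-u$ be units of a ring $A$. Then for every $g\in GL_n(A)$ we have
$$\bigl([g,\delta(u)]\,J\bigr)^{4n}\in E_n(A).$$
\end{lemma}

We postpone its proof to Subsection \ref{subsec:lemma}.

\begin{proof}[The proof of Theorem \ref{th:powers}]
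Choose $h$ as in Lemma \ref{lemma:family}. Set $C=C(h)$ and $u=\Delta_n=\det C$. For a suitable sign the polynomial
$$s=\pm\Delta_2\cdots\Delta_n(1-u)$$
is monic. Let $S\in SL_n(R[X])$ be the companion matrix of $h$, so that $S(0)=T$. By the Cayley--Hamilton theorem $hC=CS$. Consider the elements $\mathbf h=(h^N)_N$ and $\mathbf S=(S^N)_N$ of $GL_n(\Pi)$. In $GL_n(\Pi_s)$ we have
$$\mathbf h=C\,\mathbf S\,C^{-1}.$$

\begin{enumerate}
\item By Lemma \ref{lemma:Gauss} we have $C\equiv\delta(u)$ over $\Pi_s$. So
$$\mathbf S\mathbf h^{-1}=[\mathbf S,C]\equiv[\mathbf S,\delta(u)].$$
The elements $u$ and $1-u$ are units of $\Pi_s$. By Lemma \ref{lemma:commutator} the matrix $(\mathbf S\mathbf h^{-1}J)^{4n}$ lies in $E_n(\Pi_s)$. By Proposition \ref{prop:monic} it lies in $E_n(\Pi)$. So the matrices $(S^Nh^{-N}J)^{4n}$ have bounded length in $E_n(R[X])$. Setting $X=0$, we get the statement.

\item Let $v$ be the first column of $h$ and let $w$ be the first row of $h^{-1}$. Set
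$$K=hJh^{-1}J=(1-2vw)(1-2e_1e_1^{\top}).$$
The image of $K-1$ lies in the span of $e_1$ and $v$, and
$$Ke_1=-e_1+2w_1v,\qquad Kv=-2v_1e_1+(4v_1w_1-1)v.$$
The element $v_2=\Delta_2$ is a unit of $R[X]_s$. Let $M$ be the matrix with columns $e_1,v,v_2^{-1}e_3,e_4,\dots,e_n$. Its leading principal minors are $1,v_2,1,\dots,1$, so $M\in E_n(R[X]_s)$. We get
$$M^{-1}K^NM=\begin{pmatrix}Q^N&*\\0&1_{n-2}\end{pmatrix},\qquad Q=-\begin{pmatrix}1&0\\-2w_1&1\end{pmatrix}\begin{pmatrix}1&2v_1\\0&1\end{pmatrix}.$$
Set $K_0=Q\oplus 1_{n-2}\in E_n(R[X])$. The matrix $-1_2$ is a product of six elementary matrices, so $\ell(K_0)\leq 8$. Let $\mathbf K=(K^N)_N$ and $\mathbf K_0=(K_0^N)_N$. The matrix $M^{-1}\mathbf KM\mathbf K_0^{-1}$ has entries in $\Pi_s$ and is upper unitriangular. Therefore $\mathbf K\mathbf K_0^{-1}\in E_n(\Pi_s)$. We apply Proposition \ref{prop:monic} and set $X=0$. This gives the statement with $k_0=K_0(0)$.

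\item The matrix $C\oplus u^{-1}$ lies in $E_{n+1}(\Pi_s)$ by Lemma \ref{lemma:Gauss}. It conjugates $\mathbf S\oplus 1$ to $\mathbf h\oplus 1$. So $\mathbf S\mathbf h^{-1}\oplus 1\in E_{n+1}(\Pi_s)$, and Proposition \ref{prop:monic} gives the first assertion.

Let $T_0$ be the companion matrix of determinant $1$ over $\Z[c_2,\dots,c_n]$, where the $c_i$ are independent variables. Set $\lambda(N)=\ell(T_0^N\oplus 1)$. Every companion matrix $T$ of determinant $1$ is a specialization of $T_0$, so $\ell(T^N\oplus 1)\leq\lambda(N)$. Applying the first assertion to $g=T_0^2$, we get $\lambda(2N)\leq\lambda(N)+O(1)$. Also $\lambda(N+1)\leq\lambda(N)+\lambda(1)$. Hence $\lambda(N)=O(\log N)$, and the second assertion follows from the first.\qedhere
\end{enumerate}
\end{proof}

\subsection{The proof of Theorem \ref{th:main}}

Let $\ph$ be a homogeneous quasimorphism on $E_n(R)$ with defect $D$. It is enough to show that $\ph=0$. Since $n\geq 3$, an elementary matrix is conjugate to its inverse by a diagonal matrix from $SL_n(\Z)$. So $\ph$ vanishes on elementary matrices, and
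\begin{equation}
\tag{**}
|\ph(g)|\leq D\,\ell(g).
\end{equation}

For $g\in E_n(R)$ set $\bar g=JgJ$. The function $\psi(g)=\ph(g)+\ph(\bar g)$ is a homogeneous quasimorphism. Let $T$ be the companion matrix of $g$. We have
$$(T^Ng^{-N}J)^{4n}=(T^Ng^{-N}\,\bar T^N\bar g^{-N})^{2n}.$$
The value of $\ph$ on the right-hand side differs from $2nN(\psi(T)-\psi(g))$ by at most $6nD$. By $(**)$ and the first item of Theorem \ref{th:powers}, this value is bounded in $N$. So $\psi(g)=\psi(T)$. The lengths of $T$ and $\bar T$ are bounded in terms of $n$, and hence $\psi$ is bounded. Being homogeneous, it is zero. We have proved that
$$\ph(\bar g)=-\ph(g).$$

Now let $k=gJg^{-1}J=g\bar g^{-1}$. By the last formula $|\ph(k)-2\ph(g)|\leq D$. By $(**)$ and the second item of Theorem \ref{th:powers}, the numbers $N(\ph(k)-\ph(k_0))$ are bounded. So $|\ph(k)|=|\ph(k_0)|\leq 8D$. We get $2|\ph(g)|\leq 9D$ for every $g$, and so $\ph=0$. \qed

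\begin{proof}[The proof of Corollary \ref{cor:cohomology}]
A.~Bak \cite{Bak91} proved that $SL_n(A)/E_n(A)$ is nilpotent if $A$ is noetherian of finite dimension. Applying this to the finitely generated subrings of $R$, we see that $G/E_n(R)$ is locally solvable. In particular, it is amenable. By Theorem \ref{th:main}, a homogeneous quasimorphism on $G$ vanishes on $E_n(R)$. So it descends to $G/E_n(R)$. On an amenable group all homogeneous quasimorphisms are homomorphisms \cite{Cal09}.

Let $n\geq 5$. We use three facts about the Steinberg group $St_n(R)$. The kernel of $St_n(R)\to E_n(R)$ is central \cite{vdK77}. Every central extension of $St_n(R)$ splits \cite[\S5]{Mil71}. For $R=\Z[x_1,\dots,x_k]$ the kernel is the stable group $K_2(R)=\Z/2$ \cite{Tul83}.

By the last fact and Theorem \ref{th:main}, homogeneous quasimorphisms on $St_n(\Z[x_1,\dots,x_k])$ vanish. Any element of $St_n(R)$ lies in the image of such a group, so they vanish on $St_n(R)$ for every $R$. Hence $H^2_b(St_n(R),\R)$ embeds in $H^2(St_n(R),\R)=0$. Bounded cohomology does not change when we divide by an abelian normal subgroup, and restriction to a normal subgroup with amenable quotient is injective \cite{Mon01}. So $H^2_b(E_n(R),\R)=0$ and $H^2_b(G,\R)=0$.
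\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:TT}]
Let $b$ be a quasi-cocycle with values in an $L^p$-space $V$, and let $V_0$ be the subspace of invariant vectors. Mimura \cite{Mim11} proved that the image of $b$ in $V/V_0$ is bounded. So after a bounded change we can assume that $b$ takes values in $V_0$. Let $D=\sup\|b(gh)-b(g)-b(h)\|$. For a real linear functional $\xi$ of norm $1$, the function $\xi\circ b$ is a quasimorphism with defect at most $D$. By Theorem \ref{th:main} its homogenization is zero, so $|\xi\circ b|\leq D$. Hence $\|b\|\leq D$.
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:hyperbolic}]
We use Gromov's classification of actions on hyperbolic spaces, see \cite[\S3]{CCMT15}. Set $G=E_n(R)$ and assume that some element is loxodromic. If $G$ fixes a boundary point, then the Busemann quasimorphism of this point is non-zero on loxodromic elements. This contradicts Theorem \ref{th:main}. So it is enough to find a fixed point on the boundary. The subgroups $t_{ij}(R)$ are conjugate to each other, and there are two cases.

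\begin{enumerate}
\item Their orbits are bounded. Fix a point $o$. By Lemma \ref{lemma:conjugation} the distance $d(go,tgo)=d(o,g^{-1}tgo)$ is bounded as $g$ runs over $G$ and $t$ runs over the elementary matrices. So the elementary matrices fix every point of the limit set of $G$, which is not empty.

\item Their orbits are unbounded. The group $t_{ij}(R)$ is abelian. So its limit set consists of one or two points and contains all its finite orbits on the boundary. Hence two commuting subgroups $t_{ij}(R)$, $t_{kl}(R)$ have the same limit set. Such subgroups commute if $i=k$ or $j=l$, and for $n\geq 3$ any two of them are joined by a chain of such pairs. So all the limit sets coincide, and $G$ preserves a set of one or two points. Since $G$ is perfect, it fixes these points.\qedhere
\end{enumerate}
\end{proof}

\subsection{The proof of Lemma \ref{lemma:commutator}}
\label{subsec:lemma}

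In this subsection we write columns as tuples. The group $GL_n(A)/E_n(A)$ acts on the set of $E_n(A)$-orbits of unimodular columns. The action of a diagonal matrix depends only on its determinant. A column with an invertible entry is equivalent to $e_1$. The first lemma is due to M.~Roitman \cite{Roi86}.

\begin{lemma}
\label{lemma:squares}
Let $r=(a,c_2,\dots,c_n)$ be unimodular and let $t\in A$ be invertible modulo $a$. Then $r\sim(a,t^2c_2,c_3,\dots,c_n)$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by $a,c_4,\dots,c_n$. Choose a $2\times 2$ matrix $\gamma$ with first column $(c_2,c_3)$ such that $\det\gamma-1\in\mathfrak a$. The matrix $\diag(t,t^{-1})$ lies in $E_2(A/aA)$. So there is $\eps(X)\in E_2(A[X])$ such that $\eps(0)=1$ and $\eps(1)$ reduces to this matrix modulo $a$. Let $r(X)$ be the column obtained from $r$ by replacing $(c_2,c_3)$ with the first column of $\gamma\eps(X)$.

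Let us localize at a maximal ideal $\m$. If $\mathfrak a\not\subset\m$, then $r(X)$ and $r$ have a common invertible entry. If $\mathfrak a\subset\m$, then $\gamma$ is invertible and
$$r(X)=(1\oplus\gamma\eps(X)\gamma^{-1}\oplus 1_{n-3})\,r.$$
This matrix lies in $E_n(A_\m[X])$ by normality. In both cases $r(X)\sim r$. In particular, $r(X)$ is unimodular. By Theorem \ref{th:local_global} we get
$$r\sim r(1)\sim(a,tc_2,tc_3,c_4,\dots,c_n).$$
It remains to apply $\eps(1)$ to the second and third entries and to subtract multiples of $a$.
\end{proof}

The next lemma is a form of the identity $[u][-u]=0$ from Milnor--Witt $K$-theory. As in that theory, we deduce it from a form of the Steinberg relation.

\begin{lemma}
\label{lemma:Steinberg}
Let $u$ and $1-u$ be units. Let $r=(a,c_2,\dots,c_n)$, and assume that $(a-1)(a-u)$ lies in the ideal $I$ generated by $c_2,\dots,c_n$. Then $\delta(-u)r\sim r$.
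\end{lemma}

\begin{proof}
We first show that $\delta(1-u)r\sim r$. Set $e=(a-1)/(u-1)$. Then $e(1-e)\in I$. So all the elements $a_k=1+(u-1)e^k$, $k\geq 1$, are congruent to $a$ modulo $I$. Set $z=1-X(1-e)$ and
$$r(X)=\bigl(1+(u-1)e^2z,\ zc_2,\ c_3,\dots,c_n\bigr).$$
We claim that $r(X)\sim e_1$ over $A_\m[X]$ for every maximal ideal $\m$. There are two cases.
\begin{enumerate}
\item $e\notin\m$. Then $1-e\in I_\m$, and $x=(u-1)e^2$ is a unit. Subtracting $x^{-1}c_2$ times the first entry from the second, we make the second entry equal to $-x^{-1}c_2$. Now the last $n-1$ entries generate $I_\m[X]$, and the first entry is congruent to the unit $u$ modulo this ideal.
\item $e\in\m$. Then $e\in I_\m$. So $ez$ lies in the ideal generated by $zc_2,c_3,\dots,c_n$, and the first entry is congruent to $1$ modulo this ideal.
\end{enumerate}
This proves the claim. By Theorem \ref{th:local_global} we get
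$$r\sim(a_2,c_2,\dots,c_n)=r(0)\sim r(1)=(a_3,ec_2,c_3,\dots,c_n).$$
Modulo $a_3$ we have $(1-u)e^3=1$, so $e$ is invertible modulo $a_3$. Using Lemma \ref{lemma:squares} we get
\begin{align*}
r&\sim(a_3,e^3c_2,c_3,\dots,c_n)\sim(a_3,(1-u)^{-1}c_2,c_3,\dots,c_n)\\
&\sim(a,(1-u)^{-1}c_2,c_3,\dots,c_n).
\end{align*}
So $\delta(1-u)$ fixes the orbit of $r$.

The column $(u^{-1}a,uc_2,c_3,\dots,c_n)$ lies in the same orbit. It satisfies the assumptions of the lemma with $u^{-1}$ in place of $u$. So $\delta(1-u^{-1})$ also fixes this orbit. It remains to note that $(1-u)/(1-u^{-1})=-u$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{lemma:commutator}]
We compute in the group $GL_n(A)/E_n(A)$. Let $f\in GL_n(A)$ and let $t$ be a unit such that $\delta(t)fe_1\sim fe_1$. Then $f^{-1}\delta(t)f$ commutes with all diagonal matrices. Indeed, its class contains a matrix fixing $e_1$. So it contains a matrix of the form $1\oplus f_0$, and such a matrix commutes with every $\delta(t')$.

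Set
$$\delta=\delta(u),\qquad \tau=g\delta g^{-1},\qquad \nu=\delta(-u),\qquad \nu'=\tau^{-1}\nu\tau.$$
Then $[g,\delta]J=\tau\nu^{-1}$. We have the following relations.
\begin{enumerate}
\item By Lemma \ref{lemma:squares}, every conjugate of $\delta^2$ commutes with all diagonal matrices. So $\tau^2$ commutes with $\nu$, and hence with $\nu'$. Also $g^{-1}\delta^2g$ commutes with $\delta$, which means that $\delta^2$ commutes with $\tau$. In particular, $\nu'^2=\nu^2=\delta^2$.

\item The matrix $\tau$ satisfies $(\tau-1)(\tau-u)=0$. Taking the upper left entry, we get
$$(\tau_{11}-1)(\tau_{11}-u)=-\sum_{j\geq 2}\tau_{1j}\tau_{j1}.$$
So Lemma \ref{lemma:Steinberg} applies to the column $\tau e_1$. Hence $\nu'$ commutes with $\nu$.

\item The class of $\delta^n$ contains the scalar matrix $u$, so it is central. Hence $\tau^n=\delta^n$.
\end{enumerate}
We have $(\tau\nu^{-1})^2=\tau^2\,\nu'^{-1}\nu^{-1}$, and the three factors commute. Therefore
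$$(\tau\nu^{-1})^{4n}=\tau^{4n}\,\nu'^{-2n}\,\nu^{-2n}=\tau^{4n}\delta^{-4n}=1.$$
This proves the lemma.
\end{proof}

\begin{thebibliography}{CCMT15}

\bibitem[Bak91]{Bak91} A.~Bak. Nonabelian $K$-theory: the nilpotent class of $K_1$ and general stability. \emph{$K$-Theory} 4 (1991), 363--397.

\bibitem[Bav91]{Bav91} C.~Bavard. Longueur stable des commutateurs. \emph{Enseign. Math.} 37 (1991), 109--150.

\bibitem[Cal09]{Cal09} D.~Calegari. \emph{scl}. MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem[CCMT15]{CCMT15} P.-E.~Caprace, Y.~de Cornulier, N.~Monod and R.~Tessera. Amenable hyperbolic groups. \emph{J. Eur. Math. Soc.} 17 (2015), 2903--2947.

\bibitem[CK83]{CK83} D.~Carter and G.~Keller. Bounded elementary generation of $SL_n(\mathcal O)$. \emph{Amer. J. Math.} 105 (1983), 673--687.

\bibitem[EJ10]{EJ10} M.~Ershov and A.~Jaikin-Zapirain. Property (T) for noncommutative universal lattices. \emph{Invent. Math.} 179 (2010), 303--347.

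\bibitem[Mil71]{Mil71} J.~Milnor. \emph{Introduction to algebraic $K$-theory}. Annals of Mathematics Studies 72, Princeton, 1971.

\bibitem[Mim10]{Mim10} M.~Mimura. On quasi-homomorphisms and commutators in the special linear group over a Euclidean ring. \emph{Int. Math. Res. Not.} (2010), 3519--3529.

\bibitem[Mim11]{Mim11} M.~Mimura. Fixed point properties and second bounded cohomology of universal lattices on Banach spaces. \emph{J. Reine Angew. Math.} 653 (2011), 115--134.

\bibitem[Mon01]{Mon01} N.~Monod. \emph{Continuous bounded cohomology of locally compact groups}. Lecture Notes in Math. 1758, Springer, 2001.

\bibitem[Mon06]{Mon06} N.~Monod. An invitation to bounded cohomology. In \emph{Proceedings of the ICM (Madrid, 2006)}, vol.~II, 1183--1211.

\bibitem[Nic18]{Nic18} B.~Nica. On bounded elementary generation for $SL_n$ over polynomial rings. \emph{Israel J. Math.} 225 (2018), 403--410.

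\bibitem[Rao85]{Rao85} R.~A.~Rao. An elementary transformation of a special unimodular vector to its top coefficient vector. \emph{Proc. Amer. Math. Soc.} 93 (1985), 21--24.

\bibitem[Roi86]{Roi86} M.~Roitman. On stably extended projective modules over polynomial rings. \emph{Proc. Amer. Math. Soc.} 97 (1986), 585--589.

\bibitem[Sha06]{Sha06} Y.~Shalom. The algebraization of Kazhdan's property (T). In \emph{Proceedings of the ICM (Madrid, 2006)}, vol.~II, 1283--1310.

\bibitem[Sus77]{Sus77} A.~A.~Suslin. On the structure of the special linear group over polynomial rings. \emph{Math. USSR Izv.} 11 (1977), 221--238.

\bibitem[Tul83]{Tul83} M.~S.~Tulenbaev. The Steinberg group of a polynomial ring. \emph{Math. USSR Sb.} 45 (1983), 139--154.

\bibitem[vdK77]{vdK77} W.~van der Kallen. Another presentation for Steinberg groups. \emph{Indag. Math.} 39 (1977), 304--312.

\bibitem[vdK82]{vdK82} W.~van der Kallen. $SL_3(\C[X])$ does not have bounded word length. In \emph{Algebraic $K$-theory, Part I (Oberwolfach, 1980)}, Lecture Notes in Math. 966, Springer, 1982, 357--361.

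\bibitem[Vor81]{Vor81} T.~Vorst. The general linear group of polynomial rings over regular rings. \emph{Comm. Algebra} 9 (1981), 499--509.

\end{thebibliography}
\end{document}
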